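\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\LL}{\mathcal{L}_\pi}
\newcommand{\MM}{\mathcal{M}_\pi}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
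\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}

\title[The size of newforms of large level]{The order of magnitude of newforms of large level on $\PGL(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\phi$ be an $L^2$-normalised Hecke--Maa\ss{} newform of square-free level $N$ on $\PGL(n)$, generating the representation $\pi$. For odd $n\geq5$ we determine its global sup-norm unconditionally: it is $N^{(n-1)(n-5)/8+o(1)}L(1,\pi,\mathrm{Ad})^{-1/2}$. For even $n\geq6$ the exponent is $(n^2-6n+4)/8$ and there is a further factor, which we bound from both sides by standard $L$-values on the critical line. The sharp bound in even degree thus follows from the Lindel\"of hypothesis, and it implies the Lindel\"of bound for $L(1/2,\pi)$. The main tool is a Whittaker expansion that starts in the middle of a flag and is adapted to the successive minima of a pair of lattices.
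\end{abstract}

\maketitle

\section{Introduction}

Fix $n\geq3$, and let $\Gamma_0(N)$ consist of the matrices in $\SL_n(\Z)$ whose last row is divisible by $N$, apart from its last entry. We ask how large a Hecke--Maa\ss{} cuspidal newform $\phi$ on
\[
X_n(N)=\Gamma_0(N)\bs\SL_n(\R)/\SO(n)
\]
becomes as the level $N$ grows. The measure on the symmetric space is fixed, so that $X_n(N)$ has volume $N^{n-1+o(1)}$, and we scale $\phi$ to have $\norm{\phi}_2=1$.

By a newform we mean a vector fixed by $\mathrm{O}(n)$ and by the adelic group $K_0(N)$ in a cuspidal representation $\pi$ of $\PGL_n(\A)$ of conductor $N$. When $n$ is even, this restricts us to even forms. The spectral parameter $\mu$ of $\phi$ always lies in a fixed bounded set.

\subsection{Some history}
The reference point in the level aspect is the baseline bound $\norm{\phi}_\infty\ll N^\eps$. For $n=2$ and square-free $N$, it was first improved by Blomer and Holowinsky \cite{BH}. Harcos and Templier \cite{HT2,HT3} reached the exponent $-1/6$, and Khayutin, Nelson and Steiner \cite{KNS} reached $-1/4$. The expected exponent is $-1/2$.

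In higher rank, Hu \cite{Hu} treated minimal vectors of large depth on compact sets, and Toma \cite{To1} treated compact quotients coming from division algebras. The work closest to ours is Toma's paper \cite{To2} on newforms of prime level. On a region that he calls the bulk of $X_n(N)$, he obtains the exponent $-1/(4n^2)$ for prime $n$, and $-1/(8n)$ for all $n$ under the Grand Riemann Hypothesis. He leaves the cuspidal regions open and identifies the obstacle: in higher rank there was no adequate bound from the Whittaker expansion.

In the spectral aspect the cusps are known to matter. Brumley and Templier \cite{BT} found large values there, and Blomer, Harcos and Maga \cite{BHM} proved global upper bounds. The two exponents differ already in the leading order in $n$; see \cite{FT} for recent work on this gap. Exact orders of magnitude are known in a few situations in rank one. Examples are holomorphic forms of large weight \cite{Xia} and newforms with maximally ramified central character, where Comtat \cite{Co} matched lower bounds of Templier \cite{Te} and Saha \cite{Sa}.

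\subsection{Statement of results}
Put
\[
\kappa=\Big\lfloor\frac{(n-1)^2}{4}\Big\rfloor,\qquad
\sigma_n=\frac{\kappa-(n-1)}{2}=
\begin{cases}(n-1)(n-5)/8,& n\text{ odd},\\ (n^2-6n+4)/8,& n\text{ even},\end{cases}
\]
and write $\LL=L(1,\pi,\mathrm{Ad})=\operatorname{res}_{s=1}L(s,\pi\times\tilde\pi)$. Every sup-norm below is taken over the whole of $X_n(N)$, and every statement is unconditional. The first theorem solves the sup-norm problem in odd degree $n\geq5$.

\begin{theorem}\label{thm-odd}
Let $n\geq5$ be odd and let $\phi$ be a newform of square-free level $N$. Then
\[
N^{\sigma_n-\eps}\ll \LL^{1/2}\norm{\phi}_\infty\ll N^{\sigma_n+\eps}.
\]
\end{theorem}

In even degree the standard $L$-function enters. Define
\[
\MM=\sup_{\chi,\,t}\frac{|L(\tfrac12+it,\pi\times\chi)|}{\big(q_\chi(1+|t|)\big)^{\kappa/2-1}},
\]
where $t\in\R$ and $\chi$ runs over the primitive Dirichlet characters, $q_\chi$ being the conductor.

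\begin{theorem}\label{thm-even}
Let $n\geq6$ be even and let $\phi$ be a newform of square-free level $N$. Then
\[
N^{\sigma_n-\eps}\big(1+|L(\tfrac12,\pi)|\big)\ll \LL^{1/2}\norm{\phi}_\infty\ll N^{\sigma_n+\eps}\MM .
\]
\end{theorem}

The Lindel\"of hypothesis for the twists of $\pi$ therefore extends Theorem \ref{thm-odd} to even $n\geq6$. Conversely, such an extension implies $L(1/2,\pi)\ll N^\eps$. Since $\kappa/2-1>n/4$, the convexity bound gives $\MM\ll N^{1/4+\eps}$. Any improvement of the resulting exponent $\sigma_n+1/4$ gives subconvexity for $L(1/2,\pi)$ in the level aspect. In turn, subconvexity with polynomial dependence on $\chi$ and $t$ gives such an improvement.

The lower bounds in both theorems hold for all $N$, square-free or not. As $\LL\ll N^\eps$ by \cite{Li}, we have $\norm{\phi}_\infty\gg N^{\sigma_n-\eps}$. So the baseline bound fails for \emph{every} newform of large level once $n\geq6$, and the savings of \cite{To2} cannot be made global once $n\geq5$. In the two remaining degrees we do obtain a negative exponent.

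\begin{theorem}\label{thm-small}
Let $\phi$ be a newform of square-free level $N$. Then $\LL^{1/2}\norm{\phi}_\infty\ll N^{-1/40+\eps}$ if $n=3$, and $\LL^{1/2}\norm{\phi}_\infty\ll N^{-1/100+\eps}$ if $n=4$.
\end{theorem}

We do not claim that these two exponents are sharp. The factor $\LL^{1/2}$ converts the $L^2$-normalisation into the arithmetic one. One expects $\LL\gg N^{-\eps}$, but this is not known in general, and Theorem \ref{thm-odd} shows that it is equivalent to $\norm{\phi}_\infty\ll N^{\sigma_n+\eps}$. For most forms all $L$-values can be removed. In the next statement the number of exceptions should be compared with the volume $N^{n-1}$.

\begin{corollary}\label{cor-most}
Let $n\geq5$ with $n\neq6$, let $N$ be prime and let $\delta>0$. With $O(N^{n-1-\delta+\eps})$ exceptions, the newforms of level $N$ and bounded spectral parameter satisfy
\[
N^{\sigma_n-\delta}\leq\norm{\phi}_\infty\leq N^{\sigma_n+\delta}.
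\]
\end{corollary}

\subsection{Methods}

\subsubsection{The source of the large values}
Formally, the integral of $\phi$ over $\GL(n-1)$ is the Rankin--Selberg period against the trivial representation. It is proportional to $\prod_{i=1}^{n-1}L(\frac12+\frac n2-i,\pi)$. By the functional equation, the non-central factors contribute $N^{\kappa/2}$. A central factor occurs exactly when $n$ is even. Section \ref{sec-lower} turns this into the lower bounds.

\subsubsection{Two lattices}
As in \cite{HT2,To2}, we view a point of $X_n(N)$ as a pair of lattices $E\subset F$ with $F/E\cong\Z/N\Z$. At each scale, the short vectors of $E$ and of $F$ span two nested subspaces. At a maximum of $|\phi|$, cuspidality prevents them from being the same proper subspace over a long range of scales. The successive minima therefore interlace. The analogous conditions on splitting types in the work of Larson and Vemulapalli \cite{LV} were a useful guide here. The difficult points are those where the two dimensions differ by exactly one over a long range.

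\subsubsection{A two-sided expansion}
If these dimensions are $a$ and $a+1$, then $\phi$ is close to its average over the centre of the unipotent radical of type $(a,1,n-1-a)$. This average lives on a product of two mirabolic groups, and we apply the expansion of Piatetski-Shapiro \cite{PS} and Shalika \cite{Sh} to both. Parseval's identity then gives a Fourier bound, Proposition \ref{prop-fourier}, in terms of short homomorphisms between four lattices. It does not require the Ramanujan conjecture. An elementary inequality at each scale shows that this bound suffices in all but one configuration.

That configuration occurs only in even degree. There we average over a larger unipotent group and arrive at Bessel periods for $\GL(n)\times\GL(1)$ in the sense of \cite{GGP}. These produce the $L$-values in Theorem \ref{thm-even}. Amplification is used only for Theorem \ref{thm-small}.

\subsection*{Notation}
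Implied constants may depend on $n$, on $\eps$, on the bound for $\mu$ and on an arbitrarily large exponent $A$. The values of $\eps$ and $A$ may change between lines. We may assume that $N$ is large. We write $G=\GL_n$ and $x_+=\max(x,0)$. The upper unipotent subgroup of $\GL_j$ is $U_j$, and $U=U_n$. For a unipotent group $H$, the quotient $[H]=H(\Q)\bs H(\A)$ has volume $1$. The groups $\GL_j(\Z_p)$ and $U_j(\Z_p)$ also have volume $1$. The space $V=\Q^n$ of column vectors has standard basis $\bb_1,\dots,\bb_n$, and $V_i$ is the span of $\bb_1,\dots,\bb_i$.

\section{Preliminaries on lattices}\label{sec-lattices}

\subsection{Slopes}
A lattice $\Lambda$ is a free $\Z$-module of finite rank with a Euclidean norm on $\Lambda\otimes\R$. Its \emph{degree} is minus the logarithm of its covolume. Its \emph{slopes} are minus the logarithms of its successive minima, in decreasing order. We write $\Lambda(s)$ for the rational span of the vectors of length at most $\exp(-s)$. We give $\Hom(\Lambda,\Lambda')$ the Hilbert--Schmidt norm and put
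\[
\hom(\Lambda,\Lambda')=\log\#\{Y\in\Hom(\Lambda,\Lambda'):\norm{Y}\leq1\}.
\]

Reduced bases are almost orthogonal, which gives the following standard facts up to errors $O(1)$. The slopes add up to the degree. If a subspace is spanned by vectors realising the first $j$ minima, then the sublattice it cuts out has the first $j$ slopes, and the quotient has the others. If $\Lambda,\Lambda'$ have slopes $x_i,x'_j$, then $\Hom(\Lambda,\Lambda')$ has slopes $x'_j-x_i$. Hence
\begin{equation}\label{eq-hom}
\begin{aligned}
\hom(\Lambda,\Lambda')&=\sum_{i,j}(x'_j-x_i)_++O(1)\\
&=\hom(\Lambda',\Lambda)-\deg\Hom(\Lambda',\Lambda)+O(1).
\end{aligned}
\end{equation}
Replacing the radius $1$ by another constant changes $\hom$ by $O(1)$.

\subsection{Two lattices}
For $g\in G(\A)$ put
\[
F_p=g_p\Z_p^n,\qquad E_p=g_p(\Z_p^{n-1}\oplus N\Z_p).
\]
Let $E\subset F\subset V$ be the lattices with these completions and with the norm $\norm{g_\infty^{-1}x}$. Then $F/E\cong\Z/N\Z$, and the stabiliser of all $E_p$ and $F_p$ is $gK_0(N)g^{-1}$. The endomorphisms preserving both lattices form the order
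\[
\mathcal O=\Z+\Hom(F,E).
\]
Replacing $g$ by $\gamma g$ with $\gamma\in G(\Q)$ gives an isometric pair. We can thus move any rational flag into standard position without changing $\phi(g)$.

Let $e_i^*$ and $f_i^*$ be the slopes of $E$ and $F$. Clearly $e_i^*\leq f_i^*$ and $E(s)\subset F(s)$. Define
\[
\alpha(s)=\dim E(s),\qquad r(s)=\dim F(s)/E(s),\qquad \beta(s)=\dim V/F(s).
\]
Then $\alpha+r+\beta=n$ and
\begin{equation}\label{eq-r}
\int_\R r(s)\,ds=\sum_i(f_i^*-e_i^*)=\log N+O(1).
\end{equation}

\subsection{Unipotent averages}
Fix a smooth bi-$\SO(n)$-invariant bump function on $\SL_n(\R)$ with integral $1$ and small support. Since $\mu$ is bounded, right convolution with it multiplies $\phi$ by a number of size $\asymp1$. We call this the \emph{reproducing property}. It implies that $\Phi=\phi$ satisfies
\begin{equation}\label{eq-lip}
\Phi(gx)-\Phi(g)\ll\norm{x-1}\,\norm{\phi}_\infty\qquad(g\in G(\A),\ x\in G(\R)).
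\end{equation}
The same is then true for any average $\Phi$ of left translates of $\phi$.

\begin{lemma}\label{lem-average}
Suppose that $E(s)$ and $F(s)$ are constant on an interval of length $\ell$. For $s$ in this interval let $H=1+\Hom(V/F(s),E(s))$. If $\Phi$ satisfies \eqref{eq-lip} and is left $H(\Q)$-invariant and right $K_0(N)$-invariant, then
\[
\Phi(g)-\int_{[H]}\Phi(ug)\,du\ll\exp(-\ell)\norm{\phi}_\infty .
\]
\end{lemma}

\begin{proof}
The group $H$ is abelian. All slopes of $\Lambda=\Hom(F/(F\cap F(s)),E\cap E(s))$ are at least $\ell-O(1)$. So every class in $[H]$ has a representative $1+Y$ with $Y_p\in\Lambda\otimes\Z_p$ for all $p$ and $\norm{g_\infty^{-1}Y_\infty g_\infty}\ll\exp(-\ell)$. Each $1+Y_p$ stabilises $E_p$ and $F_p$, and \eqref{eq-lip} applies at infinity.
\end{proof}

Let $S(g)=f_1^*-e_n^*$ be the spread of all the slopes.

\begin{lemma}\label{lem-decay}
If $r(s)=0$ and $\alpha(s)=j\in\{1,\dots,n-1\}$ on an interval of length $\ell$, then $\phi(g)\ll\exp(-\ell)\norm{\phi}_\infty$. Consequently
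\[
\phi(g)\ll\norm{\phi}_\infty\exp\big(-\tfrac1n(S(g)-\log N)_+\big).
\]
\end{lemma}

\begin{proof}
In the first claim $H$ is the unipotent radical of a maximal parabolic subgroup, so the average in Lemma \ref{lem-average} vanishes. By \eqref{eq-r}, the set of $s\in(e_n^*,f_1^*)$ with $r(s)=0$ has measure at least $S(g)-\log N-O(1)$. It is a union of at most $n-1$ intervals of this kind.
\end{proof}

\subsection{Iwasawa coordinates}
Write $g_v=utk$ in Iwasawa coordinates and put $f_i(g_v)=\log|t_i|_v$. Put $e_i(g_p)=f_i(g_p\diag(1,\dots,1,N))$ and $e_i(g_\infty)=f_i(g_\infty)$. Define
\[
\nu_i=f_i-e_i\geq0,\qquad \nu=\sum_i\nu_i,\qquad m_l=f_{l+1}-e_l,\qquad D=\sum_{i<j}(e_i-f_j).
\]
We extend all such functions to $G(\A)$ by summing over the places. Then $e_i(g)$ and $f_i(g)$ are the degrees of the graded pieces of $E$ and $F$ for the standard flag, and $\nu(g)=\log N$.

Suppose that $p$ divides $N$ exactly once. By the Bruhat decomposition modulo $p$, the lattice $F_p$ has a basis adapted to the standard flag such that $E_p$ arises by multiplying one basis vector by $p$. We call the index of that vector the \emph{position} of $g_p$. It is the only $i$ with $\nu_i(g_p)\neq0$.

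Throughout the paper, $a$ and $b$ are non-negative integers with $a+b=n-1$. Given $a$, let $(d_1,\dots,d_{n-1})=(e_1,\dots,e_a,f_{a+2},\dots,f_n)$ and
\[
\Delta_a=\sum_{i<j}(d_i-d_j),\qquad H_a=\sum_{i\leq a<j}(d_i-d_j),\qquad
M_a=\sum_{l\leq a}l\,m_l+\sum_{l>a}(n-l)m_l .
\]
Comparing the coefficients of the $e_i$ and $f_j$ gives
\begin{align}
\Delta_a&=D+M_a,\label{eq-Delta}\\
M_a&=\sum_{i\leq a}(f_{a+1}-e_i)+\sum_{j\geq a+2}(f_j-e_{a+1})+O(\nu).\label{eq-M}
\end{align}
The error term vanishes if $\nu_i=0$ for all $i\neq a+1$.

\section{The Whittaker newform}\label{sec-whittaker}

\subsection{Normalisation}
Each $\pi_v$ is induced from unitary square-integrable representations twisted by real powers of $|\det|$. List these exponents, repeated according to the size of the block, as $\theta_1\geq\dots\geq\theta_n$. Then $\theta_{n+1-i}=-\theta_i$, and $\theta_1\leq\theta_0=\frac12-\frac1{n^2+1}$ by \cite{LRS,MS}. We fix $\theta\in(\theta_0,\frac12)$ and put $\eta=\frac12-\theta$. We also use Li's bounds \cite{Li}
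\begin{equation}\label{eq-Li}
\LL\ll N^\eps,\qquad L(1+\eps,\pi\times\tilde\pi)\ll N^\eps .
\end{equation}

The Whittaker function of $\phi$ for the standard character $\psi$ is $c_\phi W$, where $W=\prod_vW_v$. Here $W_p(1)=1$ and $W_\infty$ is Jacquet's completed Whittaker function. For every $N$ we have
\begin{equation}\label{eq-c}
|c_\phi|^2=N^{1-n+o(1)}\LL^{-1}.
\end{equation}
Indeed, by the Rankin--Selberg method \cite{JS}, the quotient $\norm{\phi}_2^2/\vol X_n(N)$ equals
\[
|c_\phi|^2\LL\prod_{v\mid N\infty}\int_{U_{n-1}(\Q_v)\bs\GL_{n-1}(\Q_v)}|W_v(\diag(x,1))|^2\,dx,
\]
up to a factor $\asymp1$ for each $v\mid N\infty$. By \cite{Ma,Mi}, the integral at $p$ is $\sum_\lambda|s_\lambda(z)|^2p^{-|\lambda|}\asymp1$. Here $s_\lambda$ is a Schur polynomial and $z$ lists the inverse roots of $L(s,\pi_p)$. The integral at infinity is $\asymp1$ by Lemma \ref{lem-majorant} below and continuity in $\mu$.

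In the rest of this section $N$ is square-free.

\subsection{A formula at every cusp}
Write $L(s,\pi_p)=P(p^{-s})^{-1}$ and $L(s,\tilde\pi_p)=\tilde P(p^{-s})^{-1}$. For partitions $\lambda,\lambda'$ with at most $a$ and $b$ parts, define $C(\lambda,\lambda')$ by
\begin{equation}\label{eq-gen}
\sum_{\lambda,\lambda'}C(\lambda,\lambda')s_\lambda(x_1,\dots,x_a)s_{\lambda'}(y_1,\dots,y_b)
=\frac{\prod_{i,j}(1-x_iy_j)}{\prod_iP(x_i)\prod_j\tilde P(y_j)}.
\end{equation}

\begin{lemma}\label{lem-formula}
Let $g\in G(\Q_p)$. If $p\mid N$, let $a+1$ be the position of $g$. If $p\nmid N$, let $a$ be arbitrary. Then $W_p(g)=0$ unless all $m_l(g)\geq0$, and in that case
\[
|W_p(g)|=\exp(D/2)\,|C(\lambda,\lambda')|,
\]
where $\lambda_i\log p=f_{a+1}-e_i$ and $\lambda'_j\log p=f_{n+1-j}-e_{a+1}$.
\end{lemma}

\begin{proof}
Let $\tau_+$ and $\tau_-$ be the unramified principal series of $\GL_a$ and $\GL_b$ with Satake parameters $p^{1/2}x_i$ and $p^{-1/2}y_j^{-1}$. Let $W_\pm$ be their normalised spherical $\bar\psi$-Whittaker functions. Put $\sigma=\left(\begin{smallmatrix}&I_{a+1}\\I_b&\end{smallmatrix}\right)$, which has position $a+1$ when $p\mid N$. We apply the local functional equation \cite[Theorem 2.7]{JPSS2} to the right translate of $W_p$ by $\diag(I_b,g_+,1)$. It reads
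\begin{multline}\label{eq-fe}
\int_{U_b\bs\GL_b}W_p\big(\diag(g_+,1,g_-)\sigma\big)W_-(g_-)|\det g_-|^{a/2}\,dg_-\\
=\gamma(\tfrac12,\pi_p\times\tau_-,\psi)\int_{U_b\bs\GL_b}\int_{\Q_p^{a\times b}}
W_p\begin{pmatrix}g_-&&\\X&g_+&\\&&1\end{pmatrix}W_-(g_-)|\det g_-|^{-a/2}\,dX\,dg_-,
\end{multline}
as an identity of rational functions of $y$.

We integrate the double integral on the right against $W_+(g_+)|\det g_+|^{-b/2}$ over $U_a\bs\GL_a$. This converges absolutely if the $y_j$ are large and the $x_i$ are then taken small. By the Iwasawa decomposition, the result is the integral of $W_p(\diag(\cdot,1))\,\xi$ over $(U_b\times U_a)\bs\GL_{n-1}$. Here $\xi$ is the spherical section induced from $W_-\otimes W_+$ on the lower parabolic subgroup of type $(b,a)$.

Integrating first over $(U_b\times U_a)\bs U_{n-1}$ replaces $\xi$ by its Jacquet integral. By \cite{CS}, this is the normalised spherical Whittaker function of $\tau_+\boxplus\tau_-$, multiplied by $L(1,\tau_+\times\tilde\tau_-)^{-1}=\prod(1-x_iy_j)$. The defining property of the newform \cite{JPSS1,Ja,Ma} now gives the value
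\[
L(\tfrac12,\pi_p\times\tau_+)\,L(\tfrac12,\pi_p\times\tau_-)\prod_{i,j}(1-x_iy_j).
\]

Let $\mathfrak c\in\{0,1\}$ be the exponent of $p$ in $N$. We have
\[
\gamma(\tfrac12,\pi_p\times\tau_-,\psi)L(\tfrac12,\pi_p\times\tau_-)
=\epsilon(\tfrac12,\pi_p,\psi)^b\prod_j(p^{1/2}y_j)^{-\mathfrak c}\tilde P(y_j)^{-1}.
\]
We use this in \eqref{eq-fe}, one coefficient in $x$ at a time. The corresponding integral of the left side of \eqref{eq-fe} is thus \eqref{eq-gen} times $\prod_j(p^{1/2}y_j)^{-\mathfrak c}$, up to a constant of modulus $1$.

On the other hand, take $g_+=\diag(p^{\lambda_1},\dots,p^{\lambda_a})$ and $g_-=\diag(p^{\mathfrak c-\lambda'_b},\dots,p^{\mathfrak c-\lambda'_1})$, and put $g=\diag(g_+,1,g_-)\sigma$. By equivariance, $W_p(g)=0$ unless $\lambda$ and $\lambda'$ are decreasing. By \cite{CS}, the same integral equals
\[
\prod_j(p^{1/2}y_j)^{-\mathfrak c}\sum_{\lambda,\lambda'}W_p(g)\exp(-\Delta_a/2)\,p^{(|\lambda|+|\lambda'|)/2}s_\lambda(x)s_{\lambda'}(y).
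\]
Here $(|\lambda|+|\lambda'|)\log p=M_a$, and $\lambda,\lambda'$ are partitions exactly when all $m_l\geq0$. These $g$ represent all elements under consideration, modulo $U$, the centre and $K_0(N)$. The claim follows from \eqref{eq-Delta}.
\end{proof}

\subsection{Bounds}
Put $\bar l=\min(l,n-l)$. Let $\omega_p$ be the indicator function of $[0,\infty)$, and let $\omega_\infty(m)=\min(1,\exp(Am))$.

\begin{lemma}\label{lem-majorant}
Uniformly in the place $v$, we have
\[
W_v\ll\exp\Big(\frac D2+\theta\sum_l\bar l\,m_l\Big)\prod_l\omega_v(m_l).
\]
Hence, for every $a$,
\begin{equation}\label{eq-major}
W_v\ll\exp\Big(\frac{\Delta_a}2-\eta M_a\Big)\prod_l\omega_v(m_l).
\end{equation}
The same bounds hold for each right derivative of $W_\infty$.
\end{lemma}

\begin{proof}
Let $v=p$, and take $a$ as in Lemma \ref{lem-formula}. Pad the inverse roots $z$ of $P$ and $\tilde z$ of $\tilde P$ with zeros, and order them so that $|z_i|,|\tilde z_i|\leq p^{\theta_i}$. The two Cauchy identities give
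\[
C(\lambda,\lambda')=\sum_\xi(-1)^{|\xi|}s_{\lambda/\xi}(z)\,s_{\lambda'/\xi^t}(\tilde z),
\]
where $\xi$ runs over the partitions inside an $a\times b$ rectangle. This is a combination of $O(1)$ products $s_\zeta(z)s_{\zeta'}(\tilde z)$, where $\zeta\subset\lambda$ and $\zeta'\subset\lambda'$ each lack $|\xi|$ boxes. Up to a factor polynomial in $|\lambda|+|\lambda'|$, such a product is at most $p^{\sum\theta_i(\zeta_i+\zeta'_i)}$. If $ab>0$, then $\theta_a+\theta_b=\theta_a-\theta_{a+2}\geq0$, so removing the boxes does not increase the exponent. Since $\theta_1+\dots+\theta_l=\theta_1+\dots+\theta_{n-l}$, we have
\[
\log p\sum_i\theta_i(\lambda_i+\lambda'_i)=\sum_l(\theta_1+\dots+\theta_l)m_l\leq\theta_0\sum_l\bar l\,m_l .
\]
Passing from $\theta_0$ to $\theta$ absorbs the polynomial factor.

At infinity we use Givental's formula \cite{GKLO}; related bounds are in \cite{BHM}. Up to a constant, $\exp(-D/2)W_\infty$ is given on the positive torus by
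\[
\int\exp\Big(\sum_{k=1}^n\mu_k\Big(\sum_ix_{k,i}-\sum_ix_{k-1,i}\Big)
-\pi\sum_{i\leq k<n}\big(\mathrm e^{2(x_{k+1,i}-x_{k,i})}+\mathrm e^{2(x_{k,i}-x_{k+1,i+1})}\big)\Big)dx .
\]
The integral runs over real triangular arrays $(x_{k,i})_{i\leq k\leq n}$ with $x_{n,i}=f_i$. Consider the arrays for which $R$ is the least positive integer bounding from above all the differences in the second sum. For these, $x_{k,i}+(2i-k)R$ is a Gelfand--Tsetlin pattern whose long row has gaps $m_l+2R\geq0$. The weight of such a pattern lies in the convex hull of the permutations of that row. So the first sum has real part at most $\theta_0\sum\bar l\,m_l+O(R)$. These arrays have volume $O((R+\sum|m_l|)^{n^2})$, and the second sum contributes a factor $O(\exp(-\mathrm e^{R}))$. Summing over $R$ gives the first bound.

The second bound follows from \eqref{eq-Delta}. The claim on derivatives follows from the reproducing property.
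\end{proof}

\begin{lemma}\label{lem-L2}
For $g\in G(\A)$ and small $\eps>0$ we have
\[
\iint|W(\diag(g_+,1,g_-)g)|^2\,|\det g_+|^{\eps-b}|\det g_-|^{a-\eps}\,dg_+\,dg_-
\ll N^{O(\eps)}\exp\big(H_a(g)+\eps M_a(g)\big),
\]
where $g_+\in U_a(\A)\bs\GL_a(\A)$ and $g_-\in U_b(\A)\bs\GL_b(\A)$.
\end{lemma}

\begin{proof}
We work at one place $v$ and put $\hat g=\diag(g_+,1,g_-)g_v$. Use the Iwasawa decomposition of $\GL_a$ attached to $E\cap V_a$, and that of $\GL_b$ attached to $F/(F\cap V_{a+1})$. Then
\[
\exp(\Delta_a(\hat g))\,|\det g_+|^{-b}|\det g_-|^{a}\,dg_+\,dg_-
\]
is $\exp(H_a(g_v))$ times the product of two measures. One is a probability measure on the compact parts. The other is counting measure, or a fixed Lebesgue measure, in $(d_i(\hat g))_i$. For fixed compact parts the $\nu_i(\hat g)$ are fixed, so we can take the $m_l(\hat g)$ as coordinates instead of the $d_i$. By \eqref{eq-M},
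\[
|\det g_+|/|\det g_-|=\exp\big(M_a(g_v)-M_a(\hat g)+O(\nu)\big).
\]
Now \eqref{eq-major} bounds the local integral by $O(\exp(H_a(g_v)+\eps M_a(g_v)+O(\eps\nu)))$. This suffices for $v\mid N\infty$.

For $p\nmid N$, Lemma \ref{lem-formula} shows that the local integral is exactly $\exp(H_a(g_p)+\eps M_a(g_p))$ times
\[
\sum_{\lambda,\lambda'}|C(\lambda,\lambda')|^2p^{-(1+\eps)(|\lambda|+|\lambda'|)}.
\]
By Schur orthogonality on $\mathrm U(a)\times\mathrm U(b)$, this sum is the mean square of \eqref{eq-gen} on $|x_i|=|y_j|=p^{-(1+\eps)/2}$. We bound the numerator of \eqref{eq-gen} trivially and apply orthogonality and Cauchy's identity to the rest. This gives at most $(1+p^{-1-\eps})^{2ab}L(1+\eps,\pi_p\times\tilde\pi_p)^2$. The lemma follows from \eqref{eq-Li}.
\end{proof}

\section{The lower bounds}\label{sec-lower}

In this section $N$ is arbitrary. Put $\rho_i=n/2-i$ for $1\leq i\leq n-1$. Write $L^*(s,\pi)=L(s,\pi_\infty)L(s,\pi)$, and let $\zeta^*$ be the completed Riemann zeta function. For $\re(s_i-s_{i+1})>1$ we have
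\begin{equation}\label{eq-period}
\int_{\R_{>0}^{n-1}}\int_{[U_{n-1}]}\phi(\diag(uy,1))\,du\prod_iy_i^{s_i-\rho_i}\,d^\times y
=C_n\,c_\phi\frac{\prod_iL^*(\frac12+s_i,\pi)}{\prod_{i<j}\zeta^*(1+s_i-s_j)}
\end{equation}
with a constant $C_n\neq0$. Indeed, the left side is the integral of $\phi$ against the spherical minimal Eisenstein series on $\GL_{n-1}$, with the Eisenstein series unfolded. Unfolding $\phi$ instead gives the usual Rankin--Selberg integral. Its local factors are computed in \cite{CS,JPSS1,Ja} at the finite places and in \cite{St} at infinity.

Take $s_i=(1+\eps)\rho_i$, except that $s_{n/2}=it$ with $t\in\R$ if $n$ is even. Put $Y_j=y_1\cdots y_j$ and $Y=\max(Y_1,\dots,Y_{n-1},Y_{n-1}^{-1})$. At $g=\diag(uy,1)$, the lattice $F$ has the orthogonal summand $\Z\bb_n$ of degree $0$, so $f_n^*\leq0\leq f_1^*$. Since $\log Y_j=\deg(F\cap V_j)$, we get $\log Y\leq nS(g)+O(1)$. By Lemma \ref{lem-decay},
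\[
\phi(g)\ll\norm{\phi}_\infty\min\big(1,(N^n/Y)^{1/n^2}\big).
\]
Moreover $\prod y_i^{\rho_i}=Y_1\cdots Y_{n-2}Y_{n-1}^{1-n/2}$, so the integral of $\prod y_i^{\eps\rho_i}$ over $Y\leq X$ is $O(X^{O(\eps)})$. The left side of \eqref{eq-period} is therefore $O(N^{O(\eps)}\norm{\phi}_\infty)$.

We turn to the right side. Apply $2|x|\leq1+|x|^2$ to the unramified coefficients of $\log L(s,\pi)$. For $s\geq1+\eps/2$ this gives
\[
|L(s,\pi)|^{-2}\ll N^\eps\zeta(s)L(s,\pi\times\tilde\pi)\ll N^\eps,
\]
and likewise for $\tilde\pi$. So the factors with $\rho_i>0$ are $\gg N^{-\eps}$. By the functional equation, those with $\rho_i<0$ are $\gg N^{|\rho_i|-\eps}$, and these $|\rho_i|$ add up to $\kappa/2$. The denominator is $O(1)$. With Stirling's formula we obtain
\[
\norm{\phi}_\infty\gg|c_\phi|N^{\kappa/2-\eps}\cdot
\begin{cases}1,&n\text{ odd},\\ \sup_t\exp(-t^2)|L(\frac12+it,\pi)|,&n\text{ even}.\end{cases}
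\]

Finally, apply the three lines theorem to $\exp(s^2)L(s,\pi)$ on $\frac12\leq\re s\leq\frac72$. Since $|L(2,\pi)|\gg1$, the supremum above is $\gg1$. In particular
\begin{equation}\label{eq-Mlower}
\MM\gg1 .
\end{equation}
In view of \eqref{eq-c}, the lower bounds in Theorems \ref{thm-odd} and \ref{thm-even} are proved.

\section{The Fourier bound}\label{sec-fourier}

From now on $N$ is square-free.

\subsection{A two-sided expansion}
Let $U^{(a)}=1+\Hom(V/V_{a+1},V_a)$ and
\[
\phi_a(g)=\int_{[U^{(a)}]}\phi(ug)\,du .
\]
Note that $\phi_0=\phi_{n-1}=\phi$. Consider the group of matrices that preserve $V_a$ and $V_{a+1}$ and act trivially on $V_{a+1}/V_a$. Its actions on $V_{a+1}$ and on $V/V_a$ identify its quotient by $U^{(a)}$ with $R=R_+\times R_-$, where
\[
R_+=\left\{\begin{pmatrix}g_+&*\\&1\end{pmatrix}\right\}\subset\GL_{a+1},\qquad
R_-=\left\{\begin{pmatrix}1&*\\&g_-\end{pmatrix}\right\}\subset\GL_{b+1}.
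\]

Thus $x\mapsto\phi_a(xg)$ is a function on $R(\Q)\bs R(\A)$. It is cuspidal on both mirabolic factors. For example, if $1\leq j\leq a$, then an integral over $1+\Hom(V_{a+1}/V_j,V_j)$ combines with the one over $U^{(a)}$ to include the full unipotent radical $1+\Hom(V/V_j,V_j)$. The Whittaker coefficient of this function is that of $\phi$. The expansion of \cite{PS,Sh}, applied to both factors, gives
\begin{equation}\label{eq-expansion}
\phi_a(g)=c_\phi\sum_{\gamma_+\in U_a(\Q)\bs\GL_a(\Q)}\ \sum_{\gamma_-\in U_b(\Q)\bs\GL_b(\Q)}W(\diag(\gamma_+,1,\gamma_-)g).
\end{equation}

Let $\Psi$ be a non-negative function of $|\det g_+|$ and $|\det g_-|$. Parseval's identity at each step of the expansion, as in the Rankin--Selberg unfolding \cite{JS}, gives
\begin{equation}\label{eq-parseval}
\int_{R(\Q)\bs R(\A)}|\phi_a(xg)|^2\,\Psi\,dx
=|c_\phi|^2\iint|W(\diag(g_+,1,g_-)g)|^2\,\Psi\,dg_+\,dg_- .
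\end{equation}
Here $dx$ is right Haar measure, and the domain on the right is that of Lemma \ref{lem-L2}.

\subsection{From mean values to pointwise values}
Define
\[
E_+=E\cap V_a,\qquad F_+=F\cap V_{a+1},\qquad E_-=E/E_+,\qquad F_-=F/F_+ ,
\]
so that $H_a(g)=\deg\Hom(F_-,E_+)$. Let $N_+$ be the product of the $p\mid N$ with position at most $a$, and $N_-$ the product of those with position at least $a+2$. Equivalently, $N_+$ is the index of $E_+$ in $F\cap V_a$, and $N_-$ is the index of the image of $E$ in $F_-$. Put
\[
\Theta_a=\deg\Hom(F_-,E_+)+\hom(E_+,F_+)+\hom(E_-,F_-).
\]

\begin{proposition}\label{prop-fourier}
Suppose that all slopes of $E_\pm$ and $F_\pm$ lie in an interval of length $O(\log N)$. Then
\[
|\phi_a(g)|^2\ll N^\eps|c_\phi|^2\,\frac{\exp(\Theta_a)}{N_+N_-}.
\]
\end{proposition}

\begin{proof}
Let $\Lambda_+$ be the image of $\mathcal O\cap\Hom(V,V_a)$ in $\Hom(V_{a+1},V_a)$. Let $\Lambda_-$ be the image of $\mathcal O\cap\Hom(V/V_{a+1},V)$ in $\Hom(V/V_{a+1},V/V_a)$. In the basis that defines the position $k$ at $p\mid N$, the order $\mathcal O\otimes\Z_p$ is spanned by $\Hom(F_p,E_p)$ and the $(k,k)$ matrix unit. Hence $\Lambda_\pm$ contains $\Hom(F_\pm,E_\pm)$ with index $N_\pm$.

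The class of $Y\in\Lambda_\pm$ in the quotient $\Z/N_\pm\Z$ is a root modulo $N_\pm$ of the characteristic polynomial of $Y$. This polynomial is monic and integral, and it has bounded coefficients if $\norm{Y}\ll1$. As $N$ is square-free, such $Y$ lie in $O(N^\eps)$ classes. Therefore
\begin{equation}\label{eq-short}
\#\{Y\in\Lambda_\pm:\norm{Y}\ll1\}\ll N^\eps\exp(\hom(F_\pm,E_\pm)).
\end{equation}

Let $\mathcal B_\pm\subset R_\pm(\A)$ be the following product set. At $p$ it consists of the elements of $1+\Lambda_\pm\otimes\Z_p$ with unit determinant, which form a group. At infinity it consists of the $1+Y$ with $\norm{Y}\leq\frac12$, for the norm defined by $g_\infty$. Put $\mathcal B=\mathcal B_+\times\mathcal B_-$.

For $p\nmid N$, the local volume of $\mathcal B_\pm$ equals the additive volume of $\Lambda_\pm\otimes\Z_p$. At the other places, Haar volume and additive volume agree up to bounded factors. Hence
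\[
\vol\mathcal B_\pm\gg N^{-\eps}\exp(\deg\Lambda_\pm)=N^{-\eps}N_\pm\exp(\deg\Hom(F_\pm,E_\pm)).
\]
The fibres of $\mathcal B\to R(\Q)\bs R(\A)$ have at most $K=\#(R(\Q)\cap\mathcal B\mathcal B^{-1})$ elements. By \eqref{eq-short} and \eqref{eq-hom},
\begin{equation}\label{eq-ratio}
\frac{K}{\vol\mathcal B}\ll N^\eps\,\frac{\exp\big(\hom(E_+,F_+)+\hom(E_-,F_-)\big)}{N_+N_-}.
\end{equation}

Every $x\in\mathcal B$ lifts to an element $gx'g^{-1}$, where $x'$ has finite part in $K_0(N)$ and archimedean part in a fixed compact set. At $p$ we lift to $1+\mathcal O\otimes\Z_p$ using the definition of $\Lambda_\pm$, which preserves the determinant. At infinity we use orthogonal complements. By the reproducing property there is thus a fixed compact set $\Omega\subset G(\R)$ with
\[
|\phi_a(g)|^2\ll\int_\Omega|\phi_a(xgy)|^2\,dy\qquad(x\in\mathcal B).
\]

We average this over $\mathcal B$, on which $|\det g_\pm|\asymp1$. Then \eqref{eq-parseval} and Lemma \ref{lem-L2} give
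\[
|\phi_a(g)|^2\ll\frac{K}{\vol\mathcal B}\,|c_\phi|^2N^{O(\eps)}\exp\big(H_a(g)+\eps M_a(g)\big).
\]
By \eqref{eq-M} and the assumption on the slopes, $M_a(g)\ll\log N$. We conclude using \eqref{eq-ratio}.
\end{proof}

\section{Bessel periods in even degree}\label{sec-bessel}

In this section $n=2h\geq6$, so that $\kappa=h(h-1)$. Put $V_h'=V_{h-1}+\Q\bb_{h+1}$. For a vector $x$ in the span of $\bb_1,\dots,\bb_{h-1}$, let $u(x)$ send $\bb_h$ to $\bb_h+x$. Let $\tau(t)$ send $\bb_h$ to $t\bb_h$. Both matrices fix the other basis vectors. Define
\[
\Phi(t)=\int_{(\A/\Q)^{h-1}}\phi_h(u(x)\tau(t)g)\,dx\qquad(t\in\A^\times/\Q^\times).
\]

\begin{proposition}\label{prop-bessel}
Suppose that $S(g)\ll\log N$ and that, for some $s$ and $s'$,
\begin{equation}\label{eq-config}
E(s)=V_{h-1},\quad F(s)=V_h',\qquad E(s')=V_h,\quad F(s')=V_{h+1}.
\end{equation}
Then $\Phi(1)\ll|c_\phi|N^{\kappa/2+\eps}\MM$.
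\end{proposition}

\subsection{Counting flags}

\begin{lemma}\label{lem-count}
Let $g\in G(\A)$ and $T_1,\dots,T_a\geq0$, and embed $\GL_a$ in the upper left corner. The number of $\gamma\in U_a(\Q)\bs\GL_a(\Q)$ such that
\[
m_l(\gamma g_p)\geq0\ \text{ for all }p,\qquad \sum_v|m_l(\gamma g_v)|\leq T_l\qquad(1\leq l\leq a)
\]
is $O(\exp\sum_l(l(a-l)+1)T_l)$. The same holds for $\GL_a$ in the lower right corner, with $m_{n-l}$ in place of $m_l$.
\end{lemma}

\begin{proof}
Each $\gamma$ defines a complete flag in $E\cap V_a$. Its graded degrees $e_i=e_i(\gamma g)$ satisfy $e_{l+1}-e_l\leq m_l(\gamma g)\leq T_l$. Among all flags with $e_{l+1}-e_l\leq T_l$ for $l<a$, choose one with $e_1$ minimal. The first step of every other such flag is generated by a vector of length at most $\exp(-e_1)$. Counting along the chosen flag, the number of these vectors is
\[
\ll\exp\sum_j(e_j-e_1)_+\leq\exp\sum_l(a-l)T_l .
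\]
We pass to the quotient by the first step and use induction. This gives $O(\exp\sum_ll(a-l)T_l)$ flags.

A flag determines $\gamma$ up to a rational diagonal matrix. That matrix is determined up to signs by the positive integers $\exp\sum_pm_l(\gamma g_p)\leq\exp(T_l)$. For the other corner we argue in $F/(F\cap V_{n-a})$, using $f_{l+1}-f_l\leq m_l$.
\end{proof}

\subsection{The local integrals}
Let $w$ be the permutation matrix with $w\bb_h=\bb_1$ and $w\bb_i=\bb_{i+1}$ for $i<h$, fixing the other basis vectors. For $g\in G(\Q_v)$ and a quasi-character $\chi$ of $\Q_v^\times$ put
\[
B_v(g,\chi)=\int_{\Q_v^\times}\int_{\Q_v^{h-1}}W_v(wu(x)\tau(t)g)\chi(t)\,dx\,d^\times t .
\]
Let $g'$ arise from $g$ by exchanging rows $h$ and $h+1$. Define
\[
m'_l=m_l(g')\ \ (l<h),\qquad m'_h=f_{h+1}(g')-e_h(g),\qquad m'_l=m_l(g)\ \ (l>h).
\]
We have $m'_h\geq0$, because the isomorphism $V_h/V_{h-1}\to V_{h+1}/V_h'$ does not increase the norms given by $E$ on the left and by $F$ on the right.

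Since $f_h+f_{h+1}$ is the same for $g$ and $g'$, we find
\begin{equation}\label{eq-middle}
f_h(g')=f_{h+1}+\nu_h-m'_h,\qquad
e_{h-1}-f_{h+2}=\nu_h+\nu_{h+1}-m'_{h-1}-m'_h-m'_{h+1}.
\end{equation}
Now write $\Delta_h=\sum_ii(n-1-i)(d_i-d_{i+1})$. The terms $i=h-1$ and $i=h$ combine to $\kappa(e_{h-1}-f_{h+2})$. Hence
\begin{equation}\label{eq-Deltah}
\Delta_h=\sum_l(l-1)(n-l)\nu_l-\kappa m'_h-\sum_{l\neq h}\bar l(n-1-\bar l)m'_l ,
\end{equation}
and the first sum is at most $\kappa\nu$.

\begin{lemma}\label{lem-bessel}
The integral $B_v(g,\chi)$ converges absolutely for $\re\chi\geq0$, and $B_\infty$ decays rapidly in vertical strips there. Moreover:
\begin{enumerate}
\item $B_p(g,\chi)=0$ unless all $m'_l\geq0$ and $\chi$ has conductor at most $\exp(m'_h)$.
\item If $p\nmid N$, all $m'_l=0$ and $\chi$ is unramified, then $B_p(g,\chi)=\omega\chi(t_0)L(\frac12,\pi_p\times\chi)$. Here $|\omega|=1$, and $\omega$ and $t_0$ depend only on $g$.
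\item For unitary $\chi$ we have, uniformly in $v$,
\[
B_v(g,\chi)\ll\exp\Big(\frac{\Delta_h}2+\eps\nu+\eps\sum_l|m'_l|\Big).
\]
If $v=\infty$ and $\chi=\mathrm{sgn}^j|\cdot|^{it}$, the right side may be multiplied by
\[
\big(1+|t|\exp(-m'_h)\big)^{-A}\prod_{l\neq h}\omega_\infty(m'_l).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Absolute values.} Put $\hat g=wu(x)\tau(t)g$. Choose a basis $v_1,\dots,v_h$ of the completion of $E\cap V_h$ that is adapted to the standard flag, and orthonormal if $v=\infty$. The vectors $(wu(x)\tau(t))^{-1}\bb_i$ for $i\leq h$ are $t^{-1}\bb_h-x,\bb_1,\dots,\bb_{h-1}$. Write
\[
t^{-1}\bb_h-x=\zeta\Big(v_h+\sum_{i<h}z_iv_i\Big),\qquad Z_j=\norm{(z_j,\dots,z_{h-1},1)}_v ,
\]
where $\zeta$ does not depend on $x$. Then $dx=|\zeta|^{h-1}\exp(\sum_{i<h}e_i(g))\,dz$. Taking wedge products gives
\begin{equation}\label{eq-wedge}
\sum_{i\leq j}e_i(\hat g)=\sum_{i<j}e_i(g)-\log(|\zeta|Z_j)\qquad(1\leq j\leq h).
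\end{equation}
The function $\Delta_h/2$ is $\sum_{j<h}\sum_{i\leq j}e_i$ plus a combination of the $f_j$ with $j\geq h+2$. These $f_j$ agree at $g$ and $\hat g$. Therefore
\[
\exp(\Delta_h(\hat g)/2)\,dx=\exp(\Delta_h(g)/2)\,\frac{dz}{Z_1\cdots Z_{h-1}} .
\]

The cases $j=1$ and $j=h$ of \eqref{eq-wedge}, together with \eqref{eq-middle}, give
\[
\log Z_1=\sum_{i=2}^he_i(\hat g)-\sum_{i<h}e_i(g)\ll\nu+\sum_l|m'_l|+\sum_l|m_l(\hat g)| .
\]
So \eqref{eq-major} implies, for some $\eps'>0$ depending on $\eps$, that
\[
|W_v(\hat g)|\,dx\ll\exp\Big(\frac{\Delta_h(g)}2+\eps\nu+\eps\sum_l|m'_l|-\frac\eta2|M_h(\hat g)|\Big)\frac{dz}{Z_1^{1+\eps'}Z_2\cdots Z_{h-1}} .
\]
By \eqref{eq-M} we have $M_h(\hat g)=M_h(g)-\log|t|+O(\nu)$, and $\nu\leq\log p$ at a finite place. The integral over $t$ is thus $O(1)$. So is the integral over $z$, because $Z_1\geq Z_j\geq\max(1,|z_j|)$. This proves the first bound in (3). The factors $\omega_v$ give rapid decay as $|t|\to\infty$, and with it convergence for $\re\chi\geq0$.

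\emph{Equivariance.} The group $U'=\{u\in U:u_{h,h+1}=0\}$ has the character
\[
\psi'(u)=\psi\Big(u_{h-1,h+1}+\sum_{i\neq h-1,h}u_{i,i+1}\Big),
\]
which is fixed by $\tau(t)$. The integral over $x$ is an integral against $\bar\psi'$ over $(U'\cap w^{-1}Uw)\bs U'$. Hence
\[
B_v(u\tau(t)g,\chi)=\psi'(u)\chi(t)^{-1}B_v(g,\chi)\qquad(u\in U').
\]

For $l\neq h$, take $Y\in\Hom(V/V_l,V_l)$. Then $1+Y\in U'$, and $\psi'(1+Y)$ depends on a single entry of $Y$. For $l=h$, take $Y\in\Hom(V/V_h',V_h)$. Then $1+Y=u\tau(1+Y_{hh})$ with $\psi'(u)=1$, so again a single entry matters. Let $Y$ range over the maps that send $F_p$ into $E_p$, or over those of norm at most $1$ if $v=\infty$. In each case the relevant entry fills the ball of radius $\exp(-m'_l)$.

At $p$, right $K_0(N)$-invariance now gives (1). At infinity we differentiate repeatedly along $Y$ and apply the first part of the proof to the derivatives of $W_\infty$. This gives the rest of (3) and the decay in vertical strips.

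\emph{The unramified case.} Under the conditions of (2), the equation $m'_h=0$ allows us to take the unipotent part of $g$ in $U'$. The other equations then show that $g\in U'\tau(\Q_p^\times)\Q_p^\times G(\Z_p)$, so we may assume $g=1$. Now $wu(x)\tau(t)w^{-1}$ has upper left block $\left(\begin{smallmatrix}t&\\tx&I_{h-1}\end{smallmatrix}\right)$. Thus $B_p(1,\chi)$ is the unramified Rankin--Selberg integral of \cite{JPSS2} for $\GL_n\times\GL_1$ with $h-1$ unipotent variables, at the point $\frac12$. Its value is $L(\frac12,\pi_p\times\chi)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-bessel}}
We insert \eqref{eq-expansion} with $a=h$ into the definition of $\Phi$. By \eqref{eq-M}, all terms have $M_h=M_h(g)-\log|t|+O(\log N)$. Lemmas \ref{lem-formula}, \ref{lem-majorant} and \ref{lem-count} therefore bound the sum of their absolute values by $O_{\phi,g}(|t|^{-A})$ for every large $A$. The same holds for derivatives. This justifies the rearrangements below.

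Suppose that $\gamma_+^{-1}V_1\subset V_{h-1}$, and let $j$ be maximal with $\gamma_+^{-1}V_j\subset V_{h-1}$. For $x=\gamma_+^{-1}\bb_j$, the matrix $\gamma_+u(x)\gamma_+^{-1}$ lies in $U_h$ and has non-zero $(j,j+1)$ entry. Such $\gamma_+$ therefore contribute nothing to the integral over $x$.

The remaining cosets are represented uniquely by $w\diag(\gamma_1,\xi)u(x)$, with $\xi\in\Q^\times$, $x\in\Q^{h-1}$ and $\gamma_1\in U_{h-1}(\Q)\bs\GL_{h-1}(\Q)$. Unfolding gives
\[
\Phi(t)=c_\phi\sum_\gamma\sum_{\xi\in\Q^\times}\int_{\A^{h-1}}W(wu(x)\tau(\xi t)\gamma g)\,dx,
\]
where $\gamma=\diag(\gamma_1,1,1,\gamma_2)$ and both $\gamma_i$ run over $U_{h-1}(\Q)\bs\GL_{h-1}(\Q)$. By Mellin inversion on $\A^\times/\Q^\times$,
\[
\Phi(1)=c_\phi\sum_\gamma\sum_\chi\int_{(A)}\prod_vB_v(\gamma g_v,\chi_v|\cdot|^s)\,\frac{ds}{2\pi i},
\]
where $\chi$ runs over the primitive Dirichlet characters.

The numbers $m'_h(\gamma g_v)$ do not depend on $\gamma$. Put
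\[
q=\exp\sum_pm'_h(g_p),\qquad q_\infty=\exp(m'_h(g_\infty)),\qquad T_l(\gamma)=\sum_v|m'_l(\gamma g_v)| .
\]
By Lemma \ref{lem-bessel}(1) we may assume that $q_\chi\mid q$ and that all $m'_l(\gamma g_p)\geq0$.

By \eqref{eq-config}, the slopes of $E\cap V_{h-1}$, $E\cap V_h$, $F\cap V_h'$ and $F\cap V_{h+1}$ are among those of $E$ and $F$, up to $O(1)$. We sum the $m'_l$ as in \eqref{eq-M} and use $S(g)\ll\log N$ to get
\begin{equation}\label{eq-logs}
\log(qq_\infty)\ll\log N,\qquad \sum_{l\neq h}\bar l\,m'_l(\gamma g)\ll\log N .
\end{equation}

Let $\mathcal S$ consist of $\infty$, the primes dividing $N$ and the primes at which some $m'_l(\gamma g_p)\neq0$. For any constant $C$ we have $C^{|\mathcal S|}\ll N^\eps\exp(\eps\sum_{l\neq h}T_l)$. By Lemma \ref{lem-bessel}(2), the product over $v\notin\mathcal S$ is the partial $L$-function $L^{\mathcal S}(\frac12+s,\pi\times\chi)$, times an exponential factor of modulus $1$ on $\re s=0$. This is entire and of polynomial growth in vertical strips, so we may move each contour to $\re s=0$. On that line each inverse Euler factor is at most $2^n$ in modulus. By the definition of $\MM$,
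\[
\sum_{q_\chi\mid q}\int_\R|L(\tfrac12+it,\pi\times\chi)|\,(1+|t|/q_\infty)^{-A}\,dt\ll\MM\,(qq_\infty)^{\kappa/2}.
\]

We now apply Lemma \ref{lem-bessel}(3) and \eqref{eq-Deltah}. The term $-\kappa m'_h$ cancels the power of $qq_\infty$, and we obtain
\[
\Phi(1)\ll|c_\phi|N^{\kappa/2+\eps}\MM\sum_\gamma\prod_{l\neq h}
\exp\Big(-\frac{\bar l(n-1-\bar l)}2m'_l(\gamma g)+\eps T_l\Big)\omega_\infty(m'_l(\gamma g_\infty)).
\]
By \eqref{eq-logs} we may insert the factor $\exp(-2\eps\sum_{l\neq h}\bar l\,m'_l(\gamma g))$ at a cost of $N^{O(\eps)}$. The factors $\omega_\infty$ then allow us to replace $m'_l(\gamma g)$ by $T_l$. The sum over $\gamma$ is therefore
\[
\ll N^{O(\eps)}\sum_\gamma\exp\Big(-\sum_{l\neq h}\Big(\frac{\bar l(n-1-\bar l)}2+\eps\Big)T_l(\gamma)\Big).
\]
We count the $\gamma_1$ by Lemma \ref{lem-count} for $g'$, and the $\gamma_2$ by the same lemma for $g$, both with $a=h-1$. Since
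\[
\frac{\bar l(n-1-\bar l)}2-\big(\bar l(h-1-\bar l)+1\big)=\frac{\bar l(\bar l+1)}2-1\geq0,
\]
the last sum is $O(1)$. \qed

\section{Final steps}\label{sec-final}

Choose $g$ with $|\phi(g)|=\norm{\phi}_\infty$. By Lemma \ref{lem-decay} we have $S(g)\leq\log N+O(1)$, and the set of $s$ with $r=0$ and $\alpha\beta>0$ has measure $O(1)$.

Fix $\ell_0>0$ so large that the error in Lemma \ref{lem-average} is at most $\frac14\norm{\phi}_\infty$ for $\ell\geq\ell_0$. For $1\leq a\leq n-2$, let $J_a$ be the interval on which $(\alpha,r,\beta)=(a,1,b)$. Put
\[
\mathcal A=\{a:|J_a|\geq\ell_0\}.
\]
Thus, outside a set of measure $O(1)$,
\begin{equation}\label{eq-dichotomy}
\alpha\beta>0\quad\Longrightarrow\quad r\geq2,\ \text{ or }\ r=1\text{ and }\alpha\in\mathcal A .
\end{equation}
By \eqref{eq-c} and \eqref{eq-Mlower}, the upper bounds in Theorems \ref{thm-odd} and \ref{thm-even} hold whenever
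\begin{equation}\label{eq-goal}
\norm{\phi}_\infty^2\ll|c_\phi|^2N^{\kappa+\eps}.
\end{equation}

\subsection{Case I: \texorpdfstring{$\mathcal A$}{A} is not empty}
Let $a\in\mathcal A$ and $s_0\in J_a$. We arrange that $E(s_0)=V_a$ and $F(s_0)=V_{a+1}$. Then $|\phi_a(g)|\geq\frac34\norm{\phi}_\infty$ by Lemma \ref{lem-average}, and Proposition \ref{prop-fourier} gives
\begin{equation}\label{eq-caseI}
\norm{\phi}_\infty^2\ll N^\eps|c_\phi|^2\exp(\Theta_a)/N_+ .
\end{equation}
Up to $O(1)$, the slopes of $E_+$ and $F_+$ are the slopes of $E$ and $F$ that are at least $s_0$. By \eqref{eq-hom}, again up to $O(1)$,
\begin{gather*}
\deg\Hom(F_-,E_+)=\int_{s>s_0}b\alpha\,ds+\int_{s<s_0}a\beta\,ds,\\
\hom(E_+,F_+)=\int_{s>s_0}(\alpha+r)(a-\alpha)\,ds,\qquad
\hom(E_-,F_-)=\int_{s<s_0}(\beta+r)(b-\beta)\,ds .
\end{gather*}
Hence $\Theta_a=\int I_a(s)\,ds+O(1)$, where
\[
I_a=\alpha(\beta-1)+ar\quad(s>s_0),\qquad I_a=\beta(\alpha-1)+br\quad(s<s_0).
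\]

In view of \eqref{eq-r}, we would like to have $I_a\leq\kappa r$. If $r\geq2$, the first summand of $I_a$ is at most $\lfloor(n-3)^2/4\rfloor=\kappa-(n-2)$. Since $a,b\leq n-2\leq\kappa$, we get
\[
I_a\leq\kappa+(n-2)(r-1)\leq\kappa r .
\]
If $\alpha\beta=0$ and $r\leq1$, then $I_a\leq(n-2)r\leq\kappa r$. By \eqref{eq-dichotomy}, it remains to consider $r=1$ and $\alpha\in\mathcal A$. In that case
\[
I_a=\alpha\beta+|a-\alpha|=\frac{(n-1)^2}4-j^2+|a-\alpha|,\qquad j=\Big|\alpha-\frac{n-1}2\Big| .
\]
Note that $(n-1)^2/4-x^2\leq\kappa$ for all $x\in\frac{n-1}2+\Z$.

Let $j_0$ be the distance from $(n-1)/2$ to $\mathcal A$. It is attained by one or two elements of $\mathcal A$, and we let $a$ be one of them. If $\alpha=a$, then $I_a\leq\kappa$. If $j>j_0$, then $|a-\alpha|\leq j+j_0\leq2j-1$, and so
\[
I_a\leq\frac{(n-1)^2}4-(j-1)^2\leq\kappa .
\]
This proves \eqref{eq-goal} when the nearest element is unique.

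Suppose that there are two nearest elements. We take the geometric mean of the two bounds \eqref{eq-caseI}. The mean of the two values of $|a-\alpha|$ is $j$, so the mean of the two values of $I_a$ is
\[
\frac{(n-1)^2}4-j(j-1).
\]
This is at most $\kappa$ unless $j=\frac12$, when it equals $\kappa+\frac12$.

We have proved \eqref{eq-goal} unless $n=2h$ is even and both $h-1$ and $h$ lie in $\mathcal A$. In that configuration we have shown
\begin{equation}\label{eq-half}
\norm{\phi}_\infty^2\ll|c_\phi|^2N^{\kappa+1/2+\eps}.
\end{equation}
To do better for $n\geq6$, let $s\in J_{h-1}$ and $s'\in J_h$. The spaces $F(s)$ and $E(s')$ both have dimension $h$, and both lie between $E(s)$ and $F(s')$.

Suppose first that $F(s)=E(s')$, and take $a=h$. We have $I_h=\kappa+1$ on $J_{h-1}$, so the estimates above give $\Theta_h\leq\kappa\log N+|J_{h-1}|+O(1)$. On the other hand, $V_h$ carries the first $h$ minima of both lattices. Therefore
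\[
\log N_+=\sum_{i\leq h}(f_i^*-e_i^*)+O(1)\geq f_h^*-e_h^*-O(1)\geq|J_{h-1}|-O(1).
\]
So \eqref{eq-caseI} gives \eqref{eq-goal}.

Suppose next that $F(s)\neq E(s')$. Then we can arrange \eqref{eq-config}. We apply Lemma \ref{lem-average} to $\phi$ on $J_h$, and then to $\phi_h$ on $J_{h-1}$. This gives $|\Phi(1)|\geq\frac12\norm{\phi}_\infty$. Proposition \ref{prop-bessel} and \eqref{eq-c} now give the upper bound of Theorem \ref{thm-even}.

\subsection{Case II: \texorpdfstring{$\mathcal A$}{A} is empty}
We use Proposition \ref{prop-fourier} for $a=n-1$ and $a=0$, where $\phi_a=\phi$.

For $a=n-1$, let $V_{n-1}$ be spanned by vectors realising the first $n-1$ minima of $F$. Then $\deg E_+=\deg F-f_n^*-\log N_++O(1)$. By \eqref{eq-hom},
\begin{align*}
\Theta_{n-1}&=\hom(F,E_+)-\deg\Hom(F,E_+)+O(1)\\
&\leq\hom(F,E)-\deg F+nf_n^*+n\log N_++O(1).
\end{align*}
For $a=0$, let $V_1$ contain a shortest vector of $E$. Then $\deg F_-=\deg E-e_1^*+\log N_-$, and in the same way
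\[
\Theta_0\leq\hom(F,E)+\deg E-ne_1^*+n\log N_-+O(1).
\]
Put $Z=e_1^*-f_n^*$. The geometric mean of the two resulting bounds gives
\begin{equation}\label{eq-caseII}
\norm{\phi}_\infty^2\ll|c_\phi|^2N^{n-3/2+\eps}\exp\big(\hom(F,E)-nZ/2\big).
\end{equation}
Here $\hom(F,E)=\int\alpha\beta\,ds+O(1)$, and $\alpha\beta>0$ exactly on an interval of length $Z_+$.

If $Z\leq0$, then $\hom(F,E)=O(1)$. Also $nZ\geq\deg E-\deg F-O(1)=-\log N-O(1)$. So \eqref{eq-caseII} is $O(|c_\phi|^2N^{n-1+\eps})$, and $n-1\leq\kappa$ for $n\geq5$.

If $Z>0$, then by \eqref{eq-dichotomy} we have $r\geq2$ on that interval, outside a set of measure $O(1)$. Hence $Z\leq\frac12\log N+O(1)$ and
\[
\hom(F,E)-\frac{nZ}2\leq\Big(\Big\lfloor\frac{(n-2)^2}4\Big\rfloor-\frac n2\Big)Z+O(1).
\]
For $n\leq5$ the bracket is negative, and the total exponent of $N$ in \eqref{eq-caseII} is at most $n-\frac32+\eps$. For $n\geq6$ the total exponent is at most $(n^2+2n-8)/8+\eps\leq\kappa+\eps$.

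Thus \eqref{eq-goal} holds in Case II for all $n\geq5$. This completes the proofs of Theorems \ref{thm-odd} and \ref{thm-even}. \qed

\subsection{Proof of Theorem \ref{thm-small}}
For $n\in\{3,4\}$ we have $\kappa+\frac12=n-\frac32$. So \eqref{eq-goal}, \eqref{eq-half} and \eqref{eq-caseII} give $\LL\norm{\phi}_\infty^2\ll N^{-1/2+\eps}$, except in Case II with $Z\leq0$. In that case we write $\exp(-Z)=N^z$ and have
\begin{equation}\label{eq-z}
\LL\norm{\phi}_\infty^2\ll N^{-1/2+nz/2+\eps}.
\end{equation}

By strong approximation we may take $g\in\SL_n(\R)$. Let $\mathcal N(m)$ count the $\gamma\in\mathcal O$ with determinant $m$ and $\norm{g^{-1}\gamma g}\ll m^{1/n}$. We use the amplifier of Blomer and Maga \cite[(6.2)]{BM}, in the form of \cite[Proposition 3.4]{To2}. For $L$ at least a fixed positive power of $N$, it gives
\[
L^{2-\eps}|\phi(g)|^2\ll L\,\mathcal N(1)+\sum_{k=1}^nL^{-(n-1)k}\sum_{p,q}\mathcal N(p^kq^{(n-1)k}),
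\]
where $p$ and $q$ run over the primes in $[L,2L]$ that do not divide $N$.

As in \cite{To1}, we count by forcing the matrices into a commutative algebra. The ring $\mathcal O/\Hom(F,E)=\Z/N\Z$ is commutative and reduced. So commutators and nilpotent elements of $\mathcal O$ lie in $\Hom(F,E)$, whose non-zero elements have norm $\gg N^z$. Let $L$ be a small constant times $N^{z/(n(n-1))}$. The matrices that we count have norm $O(L^n)$, so they commute.

They are also semisimple. Indeed, if the characteristic polynomial of $\gamma$ has a repeated root, then its radical has degree at most $n-1$. Evaluated at $\gamma$, the radical gives a nilpotent element of norm $O(L^{n(n-1)})$, which must vanish.

The matrices therefore lie in a product of number fields of total degree at most $n$. There are $O(m^\eps)$ integral ideals of norm dividing $m$. All eigenvalues of a matrix counted by $\mathcal N(m)$ have size $\asymp m^{1/n}$. So two such matrices generating the same ideal differ by a unit with bounded conjugates, and there are $O(1)$ such units. Hence $\mathcal N(m)\ll m^\eps$. With \eqref{eq-Li} we get
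\[
\LL\norm{\phi}_\infty^2\ll N^{-z/(n(n-1))+\eps}.
\]
We use this for $z\geq n(n-1)/(n^2(n-1)+2)$, and \eqref{eq-z} otherwise. The resulting exponent is $-1/(n^2(n-1)+2)$, which is $-1/20$ for $n=3$ and $-1/50$ for $n=4$. Taking square roots gives the theorem. \qed

\subsection{Proof of Corollary \ref{cor-most}}
All sums below run over the newforms in the statement, one for each $\pi$. The lower bound holds for each of them when $N$ is large. It therefore suffices to show that
\begin{equation}\label{eq-mean}
\sum_\phi\norm{\phi}_\infty\ll N^{n-1+\sigma_n+\eps}.
\end{equation}

The reproducing property and Bessel's inequality give $\sum_\phi|\phi(x)|^2\ll1$ for $x$ in any fixed compact subset of $\SL_n(\R)$. We also have
\[
|c_\phi W_\infty(x)|^2\leq\int_{U(\Z)\bs U(\R)}|\phi(ux)|^2\,du .
\]
On a fixed ball, $W_\infty$ has $L^2$-norm $\gg1$, since it is non-zero, real analytic and continuous in $\mu$. Hence $\sum_\phi|c_\phi|^2\ll1$, and \eqref{eq-c} gives $\sum_\phi\LL^{-1}\ll N^{n-1+\eps}$. By \eqref{eq-Li}, the number of forms is then also $O(N^{n-1+\eps})$. For odd $n$, Theorem \ref{thm-odd} and the Cauchy--Schwarz inequality give \eqref{eq-mean}.

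For even $n\geq8$ we need in addition that $\sum_\phi\MM^2\ll N^{n-1+\eps}$. Put $Q=q_\chi(1+|t|)$. Since $\kappa/2-1\geq n/2+1$, the convexity bound shows that the pairs $(\chi,t)$ with $Q\geq N^{1/(n+1)}$ contribute $O(1)$ to $\MM$.

For the other pairs, the analytic conductor is $O(N^{2-1/(n+1)})$. Let $X=N^{1-1/(3n+3)}$, and let $\lambda_\pi(m)$ denote the coefficients of $L(s,\pi)$. For an integer $t_0$ with $|t-t_0|\leq1$, the approximate functional equation gives
\[
|L(\tfrac12+it,\pi\times\chi)|^2\ll1+N^\eps\int_\R\Big|\sum_{m\leq X}\frac{\lambda_\pi(m)\chi(m)}{m^{1/2+\eps+it_0+iy}}\Big|^2\exp(-|y|)\,dy .
\]
Blomer's large sieve \cite[Theorem 4]{Bl} states that, for prime $N$ and $X$ at most a small multiple of $N$,
\[
\sum_\phi\Big|\sum_{m\leq X}x_m\lambda_\pi(m)\Big|^2\ll N^{n-1+\eps}\sum_{m\leq X}|x_m|^2 .
\]
So the right side of the previous display sums to $O(N^{n-1+\eps})$ over $\phi$. The weights $(q_\chi(1+|t_0|))^{2-\kappa}$ are summable over $\chi$ and $t_0$. This proves the claim, and \eqref{eq-mean} follows from Theorem \ref{thm-even} and the Cauchy--Schwarz inequality. \qed

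\end{document}
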